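\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\SpecS}{\operatorname{Spec}_{\mathrm{St}}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Almost Sure Steklov Isospectrality]
{Steklov-Isospectral Deformations of Almost Every Simply Connected Plane Domain}
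\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every simply connected plane domain of a fixed,
sufficiently high Sobolev regularity fails to be determined by its
Steklov spectrum. It lies in real-analytic families, with arbitrarily
many parameters, of pairwise noncongruent isospectral domains. This
holds in the sense of prevalence, and for Gaussian random domains with
arbitrary mean. For such a random domain, every measurable attempt to
recover the shape from the spectrum fails with probability one. The
results apply in particular within the class of strictly convex domains.
\end{abstract}

\subjclass[2020]{Primary 58J53; Secondary 58J50, 28C20, 30C35}
\keywords{Steklov spectrum, isospectral deformations, random domains,
prevalence, Schwarzian derivative}

\maketitle

\section{Introduction}

When Kac's question \cite{Kac} has a negative answer, as it does for
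plane drums \cite{GWW}, one wants to know whether the counterexamples
are exceptional. In the best understood case they are: Wolpert proved
that a closed hyperbolic surface is spectrally determined unless it lies
in a proper analytic subvariety of moduli space \cite{Wolpert}. For
random geometries, the corresponding assertion is that the shape is
almost surely a measurable function of the eigenvalues. This is
conjectured, for instance, for the Laplacian of Liouville quantum
gravity; see \cite{BW} and \cite[Problem~4.1]{Ber}.

We study these questions for the Steklov problem
\[
\Delta u=0\quad\text{in }\Omega,\qquad
\partial_\nu u=\sigma u\quad\text{on }\partial\Omega
\]
on a bounded plane domain. Its eigenvalues
$0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$, repeated according to
multiplicity, form the sequence $\SpecS(\Omega)$. We refer to
\cite{CGGS,GP} for surveys.

Most of the known inverse results point toward rigidity. Disks
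\cite{Edward,GPPS} and circular annuli \cite{JW1} are determined among
smooth plane domains. Isospectral families of smooth plane domains are
precompact, by work of Jollivet and Sharafutdinov in the simply connected
case \cite{JS2} and of Jin and Wang in general \cite{JW2}. Within classes
of polygons, almost all triangles are determined, and almost all convex
polygons are determined up to finitely many possibilities
\cite{DGMRV1,DGMRV2}.

Hu, Shi, and Tang \cite{HST} recently found the first noncongruent
Steklov-isospectral plane domains, settling
\cite[Open Problem~6]{GP}. Their domains are strictly convex and real
analytic. They occur in pairs, and they are very special: the boundary
length element is pulled back by a Blaschke product with monodromy group
$\operatorname{GL}(3,\mathbb F_2)$. Thus their theorem is compatible with
a picture like Wolpert's.

\subsection{The almost sure inverse problem and main result}

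\begin{problem}\label{prob}
Is almost every simply connected plane domain determined by its Steklov
spectrum, at least up to countably many possibilities?
\end{problem}

We show that almost none is. To give this a meaning, we describe a domain
of perimeter $2\pi$ by the logarithm of the density of its harmonic
measure, regarded as a function of arc length.

Write $\T=\R/2\pi\Z$ and $e_m(x)=e^{\iu mx}$, and let $\widehat f(m)$ be
the Fourier coefficients of $f$. Fix a real number $k\ge10$, and let
$\cH$ be the space of real functions in $H^k(\T)$ with mean zero. For
$h\in\cH$ put
\[
p_h=e^h\big/\widehat{e^h}(0),\qquad \phi_h(x)=\int_0^xp_h(y)\dd y .
\]
Then $\phi_h$ is a diffeomorphism of $\T$. Let $F_h$ be a holomorphic
function on the unit disk $\D$ whose derivative is an outer function with
\[
|F_h'(e^{\iu\phi_h(x)})|=1/p_h(x),
\]
and let $\Omega_h$ be the disk with the flat metric $|F_h'(z)\dd z|$. Its
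boundary has arc length parameter $x$. We call two such surfaces
\emph{congruent} if they are isometric.

In general $\Omega_h$ is a multisheet domain, as in \cite{JS1,JS2}. On an
open subset of $\cH$ the map $F_h$ is injective on $\overline\D$. There
$\Omega_h$ is the plane domain $F_h(\D)$, and congruence has its usual
meaning. Every Jordan domain of perimeter $2\pi$ whose Riemann map $F$
satisfies $\log F'\in H^k(\T)$ is obtained in this way. The domains with
positively curved boundary form a smaller nonempty open set.

We call $h$ \emph{flexible} if, for every $d\ge1$, there is a
real-analytic map $t\mapsto h(t)$ from a ball about $0$ in $\R^d$ to
$\cH$, with $h(0)=h$, such that the domains $\Omega_{h(t)}$ are Steklov
isospectral and pairwise noncongruent. If $\Omega_h$ is a plane domain,
or has positively curved boundary, then the same holds for the whole
family once the ball is small.

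\begin{theorem}\label{thm:main}
Let $h_0\in\cH$, $\varepsilon>0$, and $k+\frac12<s<k+\frac34$. Let $\mu$
be the law on $\cH$ of
\[
h=h_0+\varepsilon\sum_{l\ge1}l^{-s}
\bigl(\xi_le_l+\overline{\xi_l}\,e_{-l}\bigr),
\]
where the $\xi_l$ are independent standard complex Gaussian variables.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu$-almost every $h$ is flexible.
\item Let $S\subset\cH$ be a Borel set in which each Steklov spectrum is
attained by at most countably many congruence classes. Then $\mu(S)=0$.
In particular, for every Borel map $A:\R^{\mathbb N}\to\cH$,
\[
\mu\bigl\{h:\ \Omega_{A(\SpecS(\Omega_h))}
\text{ is congruent to }\Omega_h\bigr\}=0 .
\]
\item Both assertions remain true if the spectrum is supplemented by the
values of finitely many given real-analytic functions on $\cH$.
\end{enumerate}
\end{theorem}

Neither $h_0$ nor $\varepsilon$ is assumed small. Since $\mu$ has full
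support, it may be conditioned on the plane domains or on the strictly
convex ones. Part (ii) is not a formal consequence of (i), because the
isospectral partners of a typical domain could all be atypical. It says
that discarding a null set does not restore uniqueness, and neither does
passing to any subset of positive measure.

A universally measurable subset of $\cH$ is \emph{Haar null} if some
Borel probability measure vanishes on all its translates. Its complement
is then called \emph{prevalent}. This is the usual translation-invariant
notion of ``almost every'' in infinite dimensions \cite{Chr,HSY}.

\begin{corollary}\label{cor:prevalent}
The flexible elements of $\cH$ form a prevalent set. In particular, the
domains determined by their Steklov spectra lie in a Haar null set.
\end{corollary}

The results have the following limits. ``Almost every'' cannot be
replaced by ``every'', because of the disk, and it refers to the linear
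structure of $\cH$. The argument uses finite smoothness and does not
decide the analogous question for $C^\infty$ or real-analytic boundaries.
The bound $k\ge10$ has not been optimized.

\subsection{Proof strategy}

The classical model is Hill's equation, whose periodic spectrum
determines a sequence of actions and leaves the angles free \cite{MT}.
For the Steklov problem, a hint of similar behavior is Edward's spectral
invariant, which involves only the moduli of certain Fourier
coefficients \cite{Edward}. We use no integrable structure. The standard
input consists of the Riccati map, the Mellin transform, and Ramer's
theorem on nonlinear images of Gaussian measures \cite{Ramer}.

The first new ingredient is a second-order expansion of the high
eigenvalues at an arbitrary domain. We replace $h$ by the function $z$
whose second derivative is, up to a constant, the Schwarzian derivative
of $\phi_h$. The gap between $\sigma_{2n-1}$ and $\sigma_{2n}$ is then
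governed by $|\widehat z(2n)|^2$, and their mean by an explicit linear
combination of all the $|\widehat z(l)|^2$. The purpose of the Schwarzian
is that the remainder gains two powers of $n$ rather than one.

The linear combination defines a Fredholm operator on the odd
coefficients. It follows that, in terms of Fourier coefficients
$\zeta_l$ normalized to unit variance, the spectrum is locally a function
of the numbers
\[
Y_l=|\zeta_l|^2+r_l(\zeta),\qquad l\ge1,
\]
and of finitely many other analytic functions. The gain of two powers
makes the perturbations $r_l$ summable.

The second ingredient is probabilistic. The equation $Y_l=\text{const}$
degenerates where $|\zeta_l|^2$ is as small as $r_l$. By summability,
this almost surely happens for only finitely many $l$. We may therefore
move the first $N-1$ complex coefficients freely, and keep $Y_l$ fixed
for $l\ge N$ by adjusting the remaining moduli. This leaves $N+O(1)$
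equations in $2N-2$ real unknowns. Finally, we prove that the resulting
lamination is absolutely continuous. This gives (ii), and it also makes
it unnecessary to determine the rank of the remaining equations.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces the coordinates and proves the
Fredholm property. Section~\ref{sec:proof} contains the eigenvalue
expansion, the normal form, and the proof of Theorem~\ref{thm:main}.

\section{Analytic preliminaries}\label{sec:prelim}

We normalize $L^2(\T)$ so that the $e_m$ are orthonormal. We write
$|D|e_m=|m|e_m$ and $\jb m=1+|m|$, and denote the complexification of
$\cH$ by $\cH_\C$. The space $\ell^2_a$ consists of the sequences
$(x_n)_{n\ge1}$ with $\sum n^{2a}|x_n|^2<\infty$.

\subsection{The Dirichlet-to-Neumann operator in arc length}

For an increasing diffeomorphism $\phi$ of $\T$ with $\phi'\in H^k$, let
$\Lambda_\phi$ be the self-adjoint operator on $L^2(\T)$ with quadratic
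form
\[
u\longmapsto\bigl\langle|D|(u\circ\phi^{-1}),u\circ\phi^{-1}\bigr\rangle .
\]
By conformal invariance, $\Lambda_{\phi_h}$ is the Dirichlet-to-Neumann
operator of $\Omega_h$. We have
\[
\int\overline u\,|D|u\dd x=-\frac1\pi\iint\overline{u'(x)}\,u'(y)
\log\Bigl|2\sin\frac{x-y}2\Bigr|\dd x\dd y .
\]
A change of variables and two integrations by parts give
$\Lambda_\phi=|D|+R_\phi$, where $R_\phi$ has the integral kernel
\begin{equation}\label{eq:kernel}
-\frac1\pi\,\partial_x\partial_y
\log\frac{\sin\frac12(\phi(x)-\phi(y))}{\sin\frac12(x-y)} .
\end{equation}
The quotient is positive and doubly periodic. For $|x-y|\le3\pi/2$ it is
an analytic function of $x-y$ and of $\int_0^1\phi'(y+t(x-y))\dd t$.
Hence the kernel, as an element of $C^4(\T^2)$, depends analytically on
$\phi'\in C^6$. In particular, locally uniformly in $\phi$,
\begin{equation}\label{eq:entries}
|\langle R_\phi e_m,e_{m'}\rangle|\le C\jb m^{-2}\jb{m'}^{-2}.
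\end{equation}

We record the pair $\sigma_{2n-1},\sigma_{2n}$ by the two numbers
\[
\alpha_n=\frac12\Bigl(\frac1{\sigma_{2n-1}}+\frac1{\sigma_{2n}}\Bigr)-\frac1n,
\qquad
\beta_n=\frac{n^2}4\Bigl(\frac1{\sigma_{2n-1}}-\frac1{\sigma_{2n}}\Bigr)^2,
\]
which determine it.

\begin{lemma}\label{lem:holo}
For every $h_*\in\cH$ there are $n_0$ and a neighborhood of $h_*$ in
$\cH_\C$ to which $\alpha_n$ and $\beta_n$, $n\ge n_0$, extend as
holomorphic functions, bounded uniformly in $n$. Each power sum of
$\sigma_0,\dots,\sigma_{2n_0-2}$ also has a bounded holomorphic extension
there.
\end{lemma}

\begin{proof}
By \eqref{eq:entries}, $R_{\phi_{h_*}}$ is a norm limit of its
compressions to trigonometric polynomials of bounded degree. For each
compression, the eigenvalues with indices $2n-1$ and $2n$ equal $n$ when
$n$ is large. By min--max we may thus choose $n_0$ so that, at $h_*$,
both lie within $1/8$ of $n$ for all $n\ge n_0-1$.

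Take a complex neighborhood on which
$\|R_{\phi_h}-R_{\phi_{h_*}}\|<1/8$. For $n\ge n_0$ the circle
$|\sigma-n|=1/2$ defines a holomorphic Riesz projection of rank two.
Symmetric functions of the two enclosed eigenvalues are holomorphic, and
the bounds follow from the location of these eigenvalues. A single
contour around the first $2n_0-1$ eigenvalues treats the power sums.
\end{proof}

\subsection{Schwarzian coordinates}

The Schwarzian derivative
$\mathcal S\phi=\phi'''/\phi'-\frac32(\phi''/\phi')^2$ satisfies
$\mathcal S\phi_h=h''-\frac12(h')^2$. Define
\[
Z(h)=h+\tfrac12|D|^{-2}\bigl((h')^2\bigr),
\]
where $|D|^{-2}$ annihilates constants. For $z=Z(h)$, the function
$z''-\mathcal S\phi_h$ is constant. This is the Riccati map, whose
bijectivity is well known \cite{KT}.

We use Ramer's theorem \cite{Ramer} in the following form. Let $\mu_0$ be
a nondegenerate centered Gaussian measure on a separable Banach space
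$B$, with Cameron--Martin space $B_0$. Let $J:B\to B_0$ be $C^1$, and
suppose that $dJ|_{B_0}$ is Hilbert--Schmidt and continuous in the
Hilbert--Schmidt norm. If $\id+J$ is a homeomorphism of $B$ and
$\id+dJ|_{B_0}$ is everywhere invertible, then $(\id+J)_*\mu_0$ and
$\mu_0$ have the same null sets.

\begin{lemma}\label{lem:riccati}
The map $Z$ is a real-analytic diffeomorphism of $\cH$, and $Z_*\mu$ has
the same null sets as $\mu$.
\end{lemma}

\begin{proof}
The equation $Z(h)=z$ says that $e^{-h/2}$ is a periodic eigenfunction of
$-\partial_x^2-\frac12z''$. Up to scaling this operator has exactly one
positive eigenfunction, and it belongs to $H^k$. So $Z$ is bijective.

The differential $g\mapsto g+|D|^{-2}(h'g')$ is a compact perturbation of
the identity. An element of its kernel satisfies
$(e^{-h}g')'=ce^{-h}$ for a constant $c$. Integration gives $c=0$, then
$g'=0$, and so $g=0$. The inverse function theorem proves the first
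assertion.

The Cameron--Martin space of $\mu$ is $\cH\cap H^s$. The map $Z-\id$ is a
continuous quadratic map from $\cH$ to $\cH\cap H^{k+1}\subset\cH\cap H^s$.
The inclusion $H^s\subset H^k$ is Hilbert--Schmidt because $s-k>1/2$.
Thus $dZ-\id$ restricts to a continuously varying Hilbert--Schmidt
operator on the Cameron--Martin space, and $dZ$ is injective, hence
invertible, there. Apply Ramer's theorem to $g\mapsto Z(h_0+g)-h_0$.
\end{proof}

\subsection{Invariants of congruence}

Let $q_h=\mathcal S\phi_h+\frac12p_h^2$, the Schwarzian derivative of
$e^{\iu\phi_h}$. An isometry from $\Omega_h$ to $\Omega_g$ is the same as
a conformal or anticonformal automorphism of $\D$ that matches the
boundary length elements. Two maps have equal Schwarzian derivatives
exactly when they differ by a M\"obius transformation. Therefore
$\Omega_h$ and $\Omega_g$ are congruent if and only if
$q_g(x)=q_h(x_0\pm x)$ for some $x_0$ and some sign. In particular,
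congruence is a closed relation on $\cH$.

Define real-analytic functions on $\cH$ by
\[
v=\widehat q_h(3)\,\overline{\widehat q_h(2)},\qquad
c_l=\widehat q_h(l)\,\overline v^{\,l}\quad(l\ge0).
\]
A congruence either preserves all the $c_l$ or conjugates all of them.

\begin{lemma}\label{lem:congruence}
The open set $\mathcal O=\{\operatorname{Im}c_2\ne0\}$ has full
$\mu$-measure. At each of its points, the common kernel of the
differentials $dc_l$ has dimension at most three.
\end{lemma}

\begin{proof}
The differential of $h\mapsto q_h$ at $0$ is $g\mapsto g''+g$, so
$\operatorname{Im}c_2$ is not identically zero. Trigonometric polynomials
are dense in $\cH$. Hence for every $h$ there is an $N$ such that
$\operatorname{Im}c_2$ does not vanish identically on the translate by
$h$ of the space of trigonometric polynomials of degree at most $N$ in
$\cH$. Its zero set in that affine space is Lebesgue null. Fubini's
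theorem, applied for each $N$, gives $\mu(\mathcal O)=1$.

Consider a variation with all $\dot c_l=0$ at a point of $\mathcal O$,
where $v\ne0$. Subtract from $\dot q$ the multiple of $q'$ that makes
$\arg v$ stationary. This does not change the $\dot c_l$. Since
$c_3\overline{c_2}=|v|^6$, the number $v$ is then stationary, and so is
every $\widehat q(l)$. Thus the original $\dot q$ lies in $\R q'$.

Finally, write $\dot\phi_h=p_hX$, so that $X(0)=0$. The chain rule for
the Schwarzian gives $\dot q=X'''+2qX'+q'X$. The variations with
$\dot q=0$ therefore form a space of dimension at most two.
\end{proof}

\subsection{A discrete singular operator}

For $n,l\ge1$ put
\[
K(n,l)=
\begin{cases}
0,&l\le n,\\
\dfrac1l+\dfrac1{l-2n},&l>n,\ l\ne2n,\\[6pt]
\dfrac1l,&l=2n,
\end{cases}
\]
and $(Kx)_n=\sum_lK(n,l)x_l$. The next statement belongs to the theory of
discretized Mellin operators \cite{PS}. We give a direct proof.

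\begin{proposition}\label{prop:fredholm}
For $a\ge1$ the operator $K$ is bounded on $\ell^2_a$. For $a$ outside a
locally finite set, its restriction to the sequences supported on the odd
integers is a Fredholm operator into $\ell^2_a$.
\end{proposition}

\begin{proof}
On $\R^2$ define
\[
A(x,y)=\Bigl(\frac yx\Bigr)^a\Bigl(\frac1x+\frac1{x-y}\Bigr)
\quad\text{if }0<\frac yx<2,
\]
and $A(x,y)=0$ otherwise. For $l\ne2n$,
\begin{equation}\label{eq:KA}
n^aK(n,l)\,l^{-a}=2^{-a-1}A(l/2,n).
\end{equation}
Write $A=(x-y)^{-1}+B$. The function $B$ is homogeneous of degree $-1$
and locally Lipschitz away from the origin; note that $A$ vanishes on the
line $y=2x$. Hence
\[
|B|\le\frac C{|x|+|y|},\qquad|\nabla B|\le\frac C{(|x|+|y|)^2}.
\]
Hilbert's inequalities now show that $K$ is bounded. They also show that
the principal value operator $\mathcal A$ with kernel $A$ is bounded on
$L^2(\R)$.

The operator $\mathcal A$ preserves the two half-lines. On each of them
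the Mellin transform turns it into multiplication by
\[
\mathfrak m(\lambda)=\mathrm{p.v.}\!\int_0^2t^\lambda\,\frac{2-t}{1-t}\dd t,
\qquad\operatorname{Re}\lambda=a-\tfrac12,
\]
up to sign. This function is holomorphic for
$\operatorname{Re}\lambda>-1$. The substitution $t=e^u$ and the
Riemann--Lebesgue lemma give $\mathfrak m(\lambda)\to\mp\iu\pi$ as
$\operatorname{Im}\lambda\to\pm\infty$, locally uniformly in
$\operatorname{Re}\lambda$. So $\mathfrak m$ has finitely many zeros in
each closed vertical strip of its domain. Consequently $\mathcal A$ is
invertible for $a$ outside a locally finite set. Fix such an $a$.

Let $P$ be the projection of $L^2(\R)$ onto the functions with Fourier
transform supported in $[-\pi,\pi]$. It commutes with the Hilbert
transform. Using a smooth cutoff, split $B=B_0+B_1$, with $B_0$ supported
in $[-\frac14,\frac14]^2$ and $B_1$ vanishing near the origin. We use the
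same letters for the operators. Since $\mathbf 1_{[-1,1]}P$ is
Hilbert--Schmidt, $B_0P$ and $PB_0$ are compact. Since
$\nabla B_1\in L^2(\R^2)$, the operators $(1-P)B_1$ and $B_1(1-P)$ are
Hilbert--Schmidt. Thus $[P,\mathcal A]$ is compact, and $P\mathcal AP$ is
Fredholm on the range of $P$.

Let $\sinc x=\sin(\pi x)/(\pi x)$. Its translates by $y\in\Z$ form an
orthonormal basis of that range, and so do its translates by
$x\in\Z+\frac12$. We compute the matrix of $P\mathcal AP$ from the first
basis to the second. The identity
\[
\mathrm{p.v.}\!\int\frac{\sinc y}{x-y}\dd y=\frac{1-\cos\pi x}x
\]
shows that the singular part contributes exactly $(x-y)^{-1}$. The
entries of $PB_1P$ are the values of $\widetilde B=(P\otimes P)B_1$ on
the lattice $(\Z+\frac12)\times\Z$.

Now $B_1-\widetilde B\in L^2(\R^2)$. The suprema of $|\nabla B_1|$ over
the unit squares centered at the lattice points are square summable. The
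same is true of $|\nabla\widetilde B|$, by the Sobolev inequality,
because $\nabla\widetilde B$ is a band-limited $L^2$ function. Hence the
lattice values of $B_1-\widetilde B$ are square summable. Also $B_0$
vanishes on the lattice.

It follows that the matrix $(A(x,y))$ on this lattice is a compact
perturbation of a Fredholm operator. Its block $x,y>0$ is a direct
summand, so it is Fredholm too. Transposition and \eqref{eq:KA} finish
the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

From now on we use $z=Z(h)$ as the coordinate, and we regard sets and
functions on $\cH$ as depending on $z$. By Lemma~\ref{lem:riccati}, null
sets are unchanged if we give $z$, rather than $h$, the law $\mu$. We do
so.

\subsection{Second-order eigenvalue asymptotics}

Fix $z_*=Z(h_*)$ and take $n_0$ from Lemma~\ref{lem:holo}. Put
$I_l=\widehat z(l)\widehat z(-l)$, and for $n\ge n_0$ set
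\[
E_n=\alpha_n-(KI)_n,\qquad E_n'=\beta_n-I_{2n}.
\]
For $n<n_0$ set $E_n=E_n'=0$. These functions are holomorphic and
uniformly bounded on a complex neighborhood of $z_*$.

\begin{proposition}\label{prop:asymptotics}
There is a neighborhood $\mathcal W$ of $z_*$ in $\cH$ with the following
property. Given a nonnegative sequence $g\in\ell^2_k$, let $\mathcal W_g$
be the set of $z\in\mathcal W$ with $|\widehat z(l)|\le g_l$ for all
$l\ge1$. Then
\[
\sum_{M\le n<2M}\ \sup_{\mathcal W_g}\,\bigl(|E_n|+|E_n'|\bigr)
\le CM^{-2k-2}\log M\qquad(M\ge2).
\]
\end{proposition}

\begin{proof}
It suffices to treat large $M$. All constants below are independent of
$M$ and of $z\in\mathcal W_g$.

\smallskip
\emph{Step 1: a smooth reference domain.}
Let $\phi=\phi_h$ and $L=M^{99/100}$. Define $\phi_0$ by deleting the
frequencies above $L$ from $\phi-\id$. If $\mathcal W$ is small and $M$
is large, both $\phi$ and $\phi_0$ lie in a small $H^{k+1}$-neighborhood
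of $\phi_{h_*}$. Write
\[
\phi=\phi_0\circ\chi,\qquad\chi=\id+X,\qquad
\psi=\chi^{-1},\qquad\psi'=1+f .
\]
The diffeomorphisms of class $H^{k+1}$ form a topological group
\cite{IKT}, so $\|X\|_{H^{k+1}}\le C$. Moreover
$\|X\|_{L^2}\le C\|\phi-\phi_0\|_{L^2}\le CL^{-k-1}$. Interpolation gives
$\|X\|_{H^j}\le CL^{j-k-1}$ for $0\le j\le k+1$, and hence
$\|f\|_\infty\le CL^{1-k}$. Put $\eta=ML^{1-k}$. Since $k\ge10$,
\begin{equation}\label{eq:small}
\|X\|_{H^3}^2\le CM^{-k-5},\qquad M\|f\|_\infty\le C\eta,\qquad
\eta^3\le M^{-2k-3}.
\end{equation}
The substitution $u\mapsto u\circ\psi$ shows that $\SpecS(\Omega_h)$ is
the spectrum of
\begin{equation}\label{eq:pencil}
\Lambda_{\phi_0}u=\sigma(1+f)u .
\end{equation}

Let $V=\mathcal S\phi_0$, which is bounded in $H^{k-2}$. We have
$\|\phi_0'\|_{C^j}\le C_jL^j$ for every $j$. Thus $V$ and the kernel
\eqref{eq:kernel} of $R_{\phi_0}$ have $C^j$ norms at most $C_jL^{j+2}$.
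Their Fourier coefficients at frequencies above $M/8$, summed with any
polynomial weight, are therefore $O(M^{-j})$ for every $j$. We call such
quantities negligible.

\smallskip
\emph{Step 2: comparison of $f$ with $z$.}
Expanding $\mathcal S\phi=(V\circ\chi)(\chi')^2+\mathcal S\chi$ gives
\[
\|\mathcal S\phi-V-X'''-2VX'-V'X\|_{L^2}\le C\|X\|_{H^3}^2 .
\]
Taking Fourier coefficients, we obtain for $l\ge M/4$
\begin{equation}\label{eq:zX}
l^2\,|\widehat z(l)-\widehat{X'}(l)|
\le C\sum_{|j|\le M/8}\jb j^{-2}\,|\widehat{X'}(l-j)|+CM^{-k-5}.
\end{equation}
Since $|\widehat{X'}(m)|\le C\jb m^{-k}$, this first gives
$|\widehat{X'}(l)|\le g_l+CM^{-k-2}$ for $l\ge M/4$. For $l\ge M/2$ we
insert this improved bound into the right side of \eqref{eq:zX}.

Next, $1+f=1/(1+X'\circ\psi)$ and
$\|X''\circ\psi-X''\|_{L^2}\le C\|X\|_\infty\|X'''\|_{L^2}$. Hence
$\|f+X'\|_{H^1}\le C\|X\|_{H^3}^2$. For $l\ge M/2$ define
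\[
\gamma_l=\sum_{|j|\le M/8}\jb j^{-2}g_{l-j}+\frac{M^{-k}}l .
\]
This sequence does not depend on $z$, and the preceding estimates give
\begin{equation}\label{eq:envelope}
|\widehat z(l)|\le\gamma_l,\qquad
|\widehat f(l)+\widehat z(l)|\le CM^{-2}\gamma_l,\qquad
\sum_{l\ge M/2}\gamma_l^2\le CM^{-2k}.
\end{equation}

\smallskip
\emph{Step 3: reduction to a matrix of size two.}
Let $\Pi$ be the projection onto the frequencies $|m|\le M/2$. In
\eqref{eq:pencil} replace $\Lambda_{\phi_0}$ by
$\widetilde\Lambda=|D|+\Pi R_{\phi_0}\Pi$. By min--max, the eigenvalues
change by a negligible amount, and we keep their names.

Let $M\le n<2M$. Then $n$ is a double eigenvalue of $\widetilde\Lambda$,
with eigenvectors $e_{\pm n}$. It has distance one from the rest of the
spectrum, and exactly $2n-1$ eigenvalues lie below it. Let $P_n$ be its
eigenprojection, and put $G=(\widetilde\Lambda-n)^{-1}(1-P_n)$. By
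min--max, $\sigma_{2n-1}$ and $\sigma_{2n}$ are $n+O(\eta)$.

For $\sigma=n+O(\eta)$, the compression of
$\widetilde\Lambda-\sigma(1+f)$ to the range of $1-P_n$ has exactly
$2n-1$ negative eigenvalues, and its inverse is $G+O(\eta)$. The Schur
complement of this block, divided by $\sigma$, is the Hermitian matrix
\[
\frac n\sigma-1-W+O(\eta^3),\qquad W=P_nfP_n+nP_nfGfP_n .
\]
Counting negative and zero eigenvalues shows that this matrix is singular
and nonnegative at $\sigma=\sigma_{2n-1}$, and singular and nonpositive
at $\sigma=\sigma_{2n}$. Therefore $n/\sigma_{2n-1}-1$ and
$n/\sigma_{2n}-1$ are the two eigenvalues of $W$, up to $O(\eta^3)$.

We have $\widehat f(0)=0$, and all the operators commute with complex
conjugation. So both diagonal entries of $W$ equal
$n\langle G(fe_n),fe_n\rangle$. The other entries have modulus
$|\widehat f(2n)|+O(\eta^2)$. Thus
\begin{equation}\label{eq:ab}
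\alpha_n=\langle G(fe_n),fe_n\rangle+O(\eta^3),\qquad
\beta_n=|\widehat f(2n)|^2+O(\eta^3).
\end{equation}

\smallskip
\emph{Step 4: evaluation.}
Let $G_0=(|D|-n)^{-1}(1-P_n)$. Pairing the indices $m=n\pm l$, we find
\[
\langle G_0(fe_n),fe_n\rangle
=\sum_{|m|\ne n}\frac{|\widehat f(m-n)|^2}{|m|-n}
=\sum_{l\ge1}K(n,l)\,|\widehat f(l)|^2,
\]
because the two terms cancel when $l\le n$. The operators $G$ and $G_0$
differ only on the range of $\Pi$, where $\|G_0\|\le2/M$. A Neumann
series and \eqref{eq:entries} give
\[
|\langle(G-G_0)e_m,e_{m'}\rangle|\le CM^{-2}\jb m^{-2}\jb{m'}^{-2}.
\]
By \eqref{eq:small}, \eqref{eq:envelope}, and \eqref{eq:ab}, the quantity
$|E_n|+|E_n'|$ is therefore at most
\[
\frac C{M^2}\biggl[\Bigl(\sum_{|m|\le M/2}\frac{\gamma_{n-m}}{\jb m^2}\Bigr)^2
+\sum_{l>n}|K(n,l)|\gamma_l^2+\gamma_{2n}^2\biggr]+CM^{-2k-3}.
\]
This bound is independent of $z$. Sum it over $M\le n<2M$, using Young's
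inequality, \eqref{eq:envelope}, and
$\sum_{M\le n<2M}|K(n,l)|\le C\log M$.
\end{proof}

\subsection{A normal form with summable remainder}

Introduce the normalized coordinates
\[
\zeta_l=\varepsilon^{-1}l^s\,\widehat z(l),\qquad
w_l=\varepsilon^{-1}l^s\,\widehat h_0(l)\qquad(l\ge1).
\]
Then $\mu$ is the product of the measures with densities
$\pi^{-1}e^{-|\zeta_l-w_l|^2}$. The restriction on $s$ allows us to fix
$\delta>0$ and $a$ with
\begin{equation}\label{eq:exponents}
s-k-\delta>\tfrac12,\qquad 2s+\delta+\tfrac12<a<2k+2,
\end{equation}
where $a$ is not an exceptional value in
Proposition~\ref{prop:fredholm}.

A \emph{box} is a product $\cQ=\prod_{l\ge1}U_l$ of open disks in $\C$
such that $U_l=\{|\zeta_l-w_l|<l^\delta\}$ for all large $l$. By
\eqref{eq:exponents}, boxes are subsets of $\cH$, and the space
$\ell^\infty$ of bounded sequences $(\zeta_l)$ embeds continuously in
$\cH$. We complexify each coordinate plane $\C=\R^2$ to $\C^2$, and put
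\[
\cQ_\tau=\{\zeta+\omega:\ \zeta\in\cQ,\ \omega\in\ell^\infty(\C^2),\
\|\omega\|_\infty<\tau\}\subset\cH_\C .
\]
A function on $\cQ_\tau$ is \emph{regular} if it is real on
$\cQ_\tau\cap\cH$ and is a uniform limit of bounded holomorphic functions
defined on neighborhoods of $\cQ_\tau$ in $\cH_\C$. Such a function is
continuous, and it is holomorphic in $\omega$.

\begin{proposition}\label{prop:normal}
Up to a null set, $\cH$ is covered by countably many boxes $\cQ$, each of
which has the following property. There are $\tau\in(0,1)$, positive
numbers $\rho_l$, and regular functions $\Psi_1,\dots,\Psi_{m_0}$ and
$r_1,r_2,\dots$ on $\cQ_\tau$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|r_l|\le\rho_l$ and $\sum_ll^\delta\rho_l<\infty$;
\item two points of $\cQ_\tau\cap\cH$ are isospectral whenever all the
functions $\Psi_j$ and $Y_l=|\zeta_l|^2+r_l$ agree at them.
\end{enumerate}
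\end{proposition}

\begin{proof}
Almost every point $z_*$ satisfies $|\zeta_l-w_l|<l^\delta$ for all large
$l$. It then lies in boxes of arbitrarily small diameter in $\cH$ whose
finitely many other disks have rational centers and radii. There are
countably many such boxes. Choose one, and $\tau_0>0$, so that
$\cQ_{2\tau_0}$ lies in the complex neighborhood given by
Lemma~\ref{lem:holo} and its real points lie in $\mathcal W$. These real
points belong to some $\mathcal W_g$, by \eqref{eq:exponents}. Let
$\epsilon_n$ be the supremum of $|E_n|+|E_n'|$ over them.

We extend the estimate of Proposition~\ref{prop:asymptotics} to complex
points. Let $\tau<\tau_0$, and write a point of $\cQ_\tau$ as
$\zeta+\omega_1+\iu\omega_2$ with $\omega_1,\omega_2$ real. The function
\[
t\longmapsto E_n\bigl(\zeta+\omega_1+t\,\tau_0\omega_2/\tau\bigr)
\]
is holomorphic and bounded by $C$ on the unit disk, and it is bounded by
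$\epsilon_n$ on the real diameter. By the two-constants theorem, its
value at $\iu\tau/\tau_0$ has modulus at most $C\epsilon_n^{1-\theta}$,
where $\theta=\frac4\pi\arctan(\tau/\tau_0)$. The same holds for $E_n'$.
H\"older's inequality gives
\[
\sum_{M\le n<2M}\epsilon_n^{1-\theta}
\le CM^\theta\bigl(M^{-2k-2}\log M\bigr)^{1-\theta}.
\]
Since $a<2k+2$, we can fix $\tau$ so small that
\begin{equation}\label{eq:sum}
\sum_nn^a\sup_{\cQ_\tau}\bigl(|E_n|+|E_n'|\bigr)<\infty .
\end{equation}

By Proposition~\ref{prop:fredholm}, there is a bounded real operator
$\mathcal R$ on $\ell^2_a$, with values supported on the odd integers,
such that $\mathcal F=1-K\mathcal R$ has finite rank. Let $E''$ be the
sequence with $E''_{2n}=E_n'$ and with vanishing odd entries. Put
\[
\widetilde r=E''+\mathcal R(E-KE'').
\]
For $n\ge n_0$ we then have the exact identities
\[
\beta_n=(I+\widetilde r\,)_{2n},\qquad
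\alpha_n=\bigl(K(I+\widetilde r\,)\bigr)_n
+\bigl(\mathcal F(E-KE'')\bigr)_n .
\]
Set $r_l=\varepsilon^{-2}l^{2s}\,\widetilde r_l$. Let the $\Psi_j$ be the
coordinates of $\mathcal F(E-KE'')$ in the range of $\mathcal F$,
together with the first $2n_0-1$ power sums of
$\sigma_0,\dots,\sigma_{2n_0-2}$. This gives (b), and all the functions
are regular by \eqref{eq:sum}.

The map $(E,E')\mapsto\widetilde r$ is linear and bounded from
$\ell^2_a\oplus\ell^2_a$ to $\ell^2_a$. Its columns of index $n$ thus
have norm at most $Cn^a$. By \eqref{eq:sum} and the triangle inequality,
the sequence $(\sup_{\cQ_\tau}|\widetilde r_l|)_l$ belongs to $\ell^2_a$.
Since $a>2s+\delta+\frac12$, the Cauchy--Schwarz inequality gives (a).
\end{proof}

\subsection{An absolutely continuous lamination}

Fix a box as in Proposition~\ref{prop:normal}. Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
|dr_l(\zeta+\omega)[\omega']|\le\frac{2\rho_l}\tau\|\omega'\|_\infty
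\qquad(\zeta\in\cQ,\ \|\omega\|_\infty\le\tau/2).
\end{equation}
Take $N$ so large that $U_l=\{|\zeta_l-w_l|<l^\delta\}$ for $l\ge N$. Let
$\cG_N$ be the set of $\zeta\in\cQ$ such that
\begin{equation}\label{eq:good}
|\zeta_l|^2\ge4\rho_l\quad(l\ge N),\qquad
\sum_{l\ge N}\frac{l^\delta\rho_l}{|\zeta_l|}\le\frac\tau{10}.
\end{equation}
The density of $\zeta_l$ is at most $1/\pi$. Hence
$\mu\{|\zeta_l|^2<4\rho_l\}\le4\rho_l$ and
$\int|\zeta_l|^{-1}\dd\mu\le3$. By the Borel--Cantelli lemma and
Proposition~\ref{prop:normal}(a), the increasing sets $\cG_N$ exhaust
$\cQ$ up to a null set.

Define $T:\cG_N\to\cH$ by
\[
(T\zeta)_l=\zeta_l\quad(l<N),\qquad
(T\zeta)_l=\frac{\zeta_l}{|\zeta_l|}\sqrt{Y_l(\zeta)}\quad(l\ge N).
\]
For $l\ge N$ we have
\begin{equation}\label{eq:move}
|(T\zeta)_l-\zeta_l|\le\rho_l/|\zeta_l|\le\tau/10 .
\end{equation}
Each coordinate of $T$ is continuous, so \eqref{eq:move} shows that $T$
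is continuous in the topology of $\cH$.

\begin{lemma}\label{lem:ac}
There is a constant $C$ such that $\mu(T^{-1}B)\le C\mu(B)$ for every
Borel set $B\subset\cH$.
\end{lemma}

\begin{proof}
By the monotone class theorem, we may assume that $B$ depends only on the
coordinates with $l\le N'$, for some $N'\ge N$. We may then replace $T$
by the map $T'$ that changes only the coordinates with $N\le l\le N'$.
Fix all the other coordinates.

The map $T'$ is injective on this slice of $\cG_N$. Indeed, if
$T'\zeta=T'\zeta'$, then $\zeta_l$ and $\zeta_l'$ have the same argument,
and $|\zeta_l|^2-|\zeta_l'|^2=r_l(\zeta')-r_l(\zeta)$. The box is convex,
so \eqref{eq:cauchy} and \eqref{eq:good} give
$\|\zeta-\zeta'\|_\infty\le\frac15\|\zeta-\zeta'\|_\infty$.

In the coordinates $(|\zeta_l|^2,\arg\zeta_l)$, Lebesgue measure has
constant density. The Jacobian of $T'$ is therefore
\[
\det\Bigl(\delta_{lj}+\frac1{2|\zeta_j|}\frac{\partial r_l}{\partial|\zeta_j|}\Bigr)
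=\det\Bigl(\delta_{lj}+\frac1{2|\zeta_l|}\frac{\partial r_l}{\partial|\zeta_j|}\Bigr),
\]
the two matrices being conjugate by a diagonal matrix. By
\eqref{eq:cauchy} and \eqref{eq:good}, the second matrix differs from the
identity by a matrix whose entries have absolute sum at most $1/10$.
This difference has trace norm at most $1/10$, so the Jacobian is at
least $9/10$.

Finally, \eqref{eq:good} and \eqref{eq:move} give
\[
\sum_{l=N}^{N'}\bigl|\,|(T'\zeta)_l-w_l|^2-|\zeta_l-w_l|^2\bigr|
\le\sum_{l\ge N}\frac{3l^\delta\rho_l}{|\zeta_l|}\le1 .
\]
Thus $T'$ changes the Gaussian density by a factor of at most $e$. The
change of variables formula and Fubini's theorem give the result, with a
constant independent of $N'$.
\end{proof}

Put $U^N=\prod_{l<N}U_l$, a convex open subset of $\R^{2N-2}$.

\begin{lemma}\label{lem:leaf}
Let $\zeta\in\cG_N$, and write $T\zeta=(u,y)$ with $u\in U^N$. There is a
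real-analytic map $\Gamma:U^N\to\cH$, with values in $\cQ_\tau$, such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item the first $N-1$ coordinates of $\Gamma(v)$ are those of $v$;
\item $Y_l\circ\Gamma$ is constant for each $l\ge N$;
\item if $\zeta'\in\cG_N$ and $T\zeta'=(v,y)$, then $\zeta'=\Gamma(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x=(x_l)_{l\ge N}$ with $\|x\|_\infty\le\tau/2$, let $\zeta(v,x)$ have
initial coordinates $v$ and remaining coordinates
$\zeta_l+x_l\zeta_l/|\zeta_l|$. Consider the equations
\[
x_l=\sqrt{|\zeta_l|^2+r_l(\zeta)-r_l(\zeta(v,x))}-|\zeta_l|
\qquad(l\ge N).
\]
The radicand differs from $|\zeta_l|^2$ by at most
$2\rho_l\le|\zeta_l|^2/2$. Hence the right side has modulus at most
$2\rho_l/|\zeta_l|\le\tau/5$. By \eqref{eq:cauchy}, its Lipschitz
constant in $x\in\ell^\infty$ is at most
$2\rho_l/(\tau|\zeta_l|)\le1/5$.

These estimates also hold for complex $x$ and for complex $v$ within
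$\tau/2$ of $U^N$. There is therefore a unique solution $x(v)$. It is
holomorphic in $v$ with values in $\ell^\infty$, and it is real for real
$v$. The map $\Gamma(v)=\zeta(v,x(v))$ satisfies (a) and (b).

In (c), the points $\zeta'$ and $\zeta$ have the same arguments and the
same values of $Y_l$ for $l\ge N$. By \eqref{eq:move}, these coordinates
differ by at most $\tau/5$. Uniqueness of the fixed point gives
$\zeta'=\Gamma(v)$.
\end{proof}

\subsection{Isospectral families and noncongruence}

Both main assertions come from the following statement.

\begin{proposition}\label{prop:fibre}
Let $S\subset\cH$ be a Borel set with $\mu(S)>0$, and let $d\ge1$. Then
there is a real-analytic submanifold of $\cH$, of finite dimension at
least $d$, on which the Steklov spectrum is constant and which meets $S$
in a set of positive volume. Finitely many given real-analytic functions
may also be required to be constant on it.
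\end{proposition}

\begin{proof}
Choose a box from Proposition~\ref{prop:normal} that meets $S$ in
positive measure. Append the given functions, if any, to the list
$\Psi_1,\dots,\Psi_{m_0}$, and continue to denote its length by $m_0$.
Then choose $N\ge m_0+d+1$ so large that $S\cap\cG_N$ contains a compact
set $S'$ of positive measure.

By Lemma~\ref{lem:ac}, the compact set $T(S')$ has positive measure. By
Fubini's theorem there is a $y$ such that $\{v:(v,y)\in T(S')\}$ has
positive Lebesgue measure. Lemma~\ref{lem:leaf} now provides an analytic
embedding $\Gamma$ for which $\Gamma^{-1}(S)$ has positive Lebesgue
measure in $U^N$.

Consider the real-analytic map
\[
\Theta=(\Psi_1,\dots,\Psi_{m_0},Y_1,\dots,Y_{N-1})\circ\Gamma:
U^N\longrightarrow\R^{m_0+N-1}.
\]
By Proposition~\ref{prop:normal}(b) and Lemma~\ref{lem:leaf}(b), the
spectrum is constant on its fibers. Outside a closed null set, $\Theta$
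has its maximal rank. There its fibers form an analytic foliation, with
leaves of dimension at least
\[
(2N-2)-(m_0+N-1)\ge d .
\]
Some chart of this foliation meets $\Gamma^{-1}(S)$ in positive measure.
By Fubini's theorem in that chart, some leaf meets it in positive volume.
The image of this leaf under $\Gamma$ is the required submanifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:prevalent}]
Let $\mathcal D_d$ be the set of points that admit a $d$-parameter family
as in the definition of flexibility. We first check that it is
measurable. After rescaling the parameter, each family is a power series
on $[-1,1]^d$ with absolutely summable coefficients in $\cH$. These
series form a separable Banach space. In it, isospectrality is a closed
condition. Pairwise noncongruence is a $G_\delta$ condition, because
congruence is a closed relation and the cube is compact. So
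$\mathcal D_d$ is a continuous image of a Borel set, and is universally
measurable.

Suppose that $\mu(\mathcal D_d)<1$. By Lemma~\ref{lem:congruence}, there
is a compact set $S\subset\mathcal O\setminus\mathcal D_d$ of positive
measure. Proposition~\ref{prop:fibre} gives an isospectral submanifold of
dimension at least $d+3$ through a point of $S$. By
Lemma~\ref{lem:congruence}, it contains a $d$-dimensional analytic
submanifold through that point on which finitely many of the $c_l$ define
an immersion. On a small ball this immersion is injective and
$\operatorname{Im}c_2$ has constant sign. Distinct points of the ball
then have invariants $(c_l)$ that are neither equal nor conjugate, so
they are noncongruent. This contradicts $S\cap\mathcal D_d=\varnothing$
and proves (i).

Let $S$ be as in (ii), and suppose that $\mu(S)>0$. We may assume
$S\subset\mathcal O$. Take an isospectral submanifold of dimension at
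least four that meets $S$ in positive volume. The intersection lies in
countably many congruence classes, so the sequence $(c_l)$ takes only
countably many values on it. Hence $(c_l)$ is constant on a subset of
positive volume. At a density point belonging to this subset, every
$dc_l$ vanishes on the tangent space. This contradicts
Lemma~\ref{lem:congruence}.

For a Borel map $A$, the set of points that $A$ reconstructs correctly is
Borel, and any two isospectral points in it are congruent. It is
therefore null, which completes (ii). The last sentence of
Proposition~\ref{prop:fibre} gives (iii) by the same arguments.

Finally, the set of nonflexible points is universally measurable and does
not depend on $h_0$. By (i), each of its translates is null for the
Gaussian measure with $h_0=0$. This proves the corollary.
\end{proof}

\end{document}
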